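\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}

\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{{\rm d}}
\newcommand{\bu}{{\bf u}}
\newcommand{\bv}{{\bf v}}
\newcommand{\ba}{{\bf a}}
\newcommand{\bmm}{{\bf m}}
\newcommand{\bn}{{\bf n}}
\newcommand{\bp}{{\bf p}}
\newcommand{\bs}{{\bf s}}
\newcommand{\bg}{{\bf g}}
\newcommand{\bff}{{\bf f}}
\newcommand{\bA}{{\bf A}}
\newcommand{\bB}{{\bf B}}
\newcommand{\bC}{{\bf C}}
\newcommand{\bG}{{\bf G}}
\newcommand{\bV}{{\bf V}}
\newcommand{\bnu}{{\boldsymbol\nu}}
\newcommand{\bxi}{{\boldsymbol\xi}}
\newcommand{\bal}{{\boldsymbol\alpha}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cG}{{\mathcal G}}
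\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\YY}{{\mathbb Y}}
\newcommand{\SSS}{{\mathbb S}}
\newcommand{\kk}{{\sf k}}
\newcommand{\inn}{{\rm in}}
\newcommand{\out}{{\rm out}}
\newcommand{\sing}{{\rm sing}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\nn}[1]{[\![#1]\!]}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Vanishing capillarity limit for reversible phase boundaries in flows with vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Reversible phase boundaries are discontinuous solutions of the isothermal Euler equations across which energy is conserved. They carry surface waves, found by Benzoni-Gavage [Nonlinear Anal.\ 1998], whose weakly nonlinear theory was completed by Benzoni-Gavage and Coulombel [arXiv 2015]. The model itself is motivated by plane traveling waves of the Euler--Korteweg system. We prove that every smooth, compact, subsonic reversible phase boundary with nonzero mass flux and an interior profile is the vanishing capillarity limit of Euler--Korteweg solutions, as long as it stays smooth. The dimension, the capillarity law, the shape of the front and the vorticity of the flow are arbitrary. Because of the surface waves, the uniform stability condition used for viscous shocks by Gu\`es, M\'etivier, Williams and Zumbrun [Arch.\ Ration.\ Mech.\ Anal.\ 2005] fails. Because of the vorticity, the energy identity that could replace it loses one derivative. The loss is recovered by showing that the wake shed by a surface wave is half a derivative smoother than the wave, uniformly in the thickness of the interface.
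\end{abstract}

\noindent{\small{\bf AMS subject classification:} 35Q35, 35L67, 35B25, 35R35, 76T10.}

\noindent{\small{\bf Keywords:} phase boundary, surface wave, Euler--Korteweg system, sharp interface limit, undercompressive shock, vorticity.}

\tableofcontents

\section{Introduction}

A liquid and its vapor can be separated by a \emph{sharp} interface, that is, by a discontinuity in the Euler equations, or by a \emph{diffuse} one, whose thickness is set by capillarity. The first description needs one jump condition more than classical shocks do. Since Slemrod \cite{Slemrod}, this condition has been read off the plane traveling waves of the second description. Without viscosity it says that energy is conserved, and the discontinuity is called a \emph{reversible phase boundary}.

The multidimensional theory of these fronts started with Benzoni-Gavage \cite{B98}. She found that they carry \emph{surface waves}, so that they are not uniformly stable in the sense of Majda \cite{Majda}. Coulombel and Secchi \cite{CS} nevertheless obtained local existence near planar fronts, with a loss of derivatives. The amplitude equation of the surface waves was derived by Benzoni-Gavage and Rosini \cite{BR}. It was shown to be well-posed by Benzoni-Gavage and Coulombel \cite{BC}, who stressed the \emph{variational} nature of the problem. All these works take the sharp model as given. They leave open whether a curved, weakly stable front of this kind describes any capillary flow at all. For classical shocks the analogous question is that of vanishing viscosity. It was answered by Goodman and Xin \cite{GX} in one dimension, and by Gu\`es, M\'etivier, Williams and Zumbrun \cite{GMWZ} in several, under a uniform stability condition that excludes surface waves. For capillary fluids, there is a local existence theory \cite{BDD} and a stability theory of plane interfaces \cite{BDDJ}. The vanishing capillarity limit is known when the limiting flow is smooth \cite{GT,AV}, and formal sharp interface expansions are available \cite{DGKR}. We know of no published convergence result across a propagating phase boundary.

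Here we prove such a result for general flows, with no symmetry, smallness or irrotationality assumption. The starting point is the variational structure put forward in \cite{BC}. In a frame attached to the front, the second variation of the energy is nonnegative up to lower order terms, and this replaces uniform stability. The main obstacle is \emph{vorticity}. For rotational perturbations this energy is not conserved, even about a constant state, and its derivative contains the curl of the unknown. Such perturbations cannot be discarded, since a surface wave traveling on a sheared flow sheds a \emph{wake} of vorticity. We show that the wake velocity is half a derivative smoother than the wave. The offending term is in effect the pairing of two wakes, so that the two half derivatives make up for the loss.

The front and its interior layer are described in \S~\ref{s:layer}, where the main theorem is stated and approximate solutions are built. Their stability is proved in \S~\ref{s:stab}. The estimate on wakes in \S~\ref{ss:wake} is used both there and in the appendix, where we solve the sharp problem linearized about a curved front. Several tools are borrowed. Combining an accurate expansion with a spectral gap in the layer goes back to de Mottoni and Schatzman \cite{dMS} and Chen \cite{Chen} for parabolic interfaces. We use Alinhac's good unknown \cite{A89} and ghost weight \cite{A01}, Weber's decomposition of the velocity, and the recovery of space derivatives from time derivatives as in Koch \cite{Koch}. That vorticity gains regularity against sound waves, away from boundaries, is exploited for instance by Luk and Speck \cite{LS}. Our dyadic summation is the $J$-method of Lions and Peetre \cite{LP}.

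\section{Phase boundaries and their interior layers}\label{s:layer}

\subsection{General framework}

Let $d\geq2$, and let the free energy $F$ and the capillarity $K>0$ be smooth functions on $(0,+\infty)$.\footnote{Only their values on a compact interval matter, so that the van der Waals law is allowed.} The pressure is $p=\rho F'-F$. The \emph{Euler--Korteweg system} in $\R^d$ reads
$$
\mbox{(EK)}\qquad\left\{\begin{array}{l}\partial_t\rho+\nabla\cdot(\rho\bu)=0\,,\\[2pt]
\partial_t\bu+\bu\cdot\nabla\bu+\nabla\mu^\eps[\rho]=0\,,\end{array}\right.\qquad
\mu^\eps[\rho]:=F'(\rho)-\eps^2\big(K\Delta\rho+\tfrac12K'|\nabla\rho|^2\big)\,.
$$
We use the following result of Benzoni-Gavage, Danchin and Descombes \cite{BDD}. For fixed $\eps>0$ and data in $(\rho_\infty,0)+H^\infty$ with density bounded away from zero, (EK) has a unique maximal solution in the same class. It can be continued as long as $\rho$ stays in a compact subset of $(0,+\infty)$ and $\|\rho\|_{W^{2,\infty}}+\|\bu\|_{W^{1,\infty}}$ stays bounded.

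For $\eps=0$, (EK) reduces to the isothermal Euler equations. Our first assumption is that we are given a piecewise smooth solution of these.
\begin{itemize}
\item[(H1)] $(\Gamma_t)_{t\in[0,T]}$ is a smooth family of compact embedded hypersurfaces without boundary, sweeping out $\Sigma\subset[0,T]\times\R^d$. The pair $(\rho,\bu)$ solves the Euler equations off $\Sigma$, is smooth up to $\Sigma$ on either side, and equals $(\rho_\infty,0)$ outside a compact set. Both $\rho$ and $p'(\rho)$ are bounded below by a positive constant.
\end{itemize}
Let $\bnu$ be a unit normal to $\Gamma_t$ and $\sigma$ the normal speed. We write $f^\pm$ for the traces on the sides $\pm\bnu$, $[f]=f^+-f^-$, and $\bu_\tau$ for the tangential velocity. We set $w^\pm:=\bu^\pm\cdot\bnu-\sigma$. The next assumption says that the fluid crosses the front subsonically, and that mass, momentum and energy are conserved.
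\begin{itemize}
\item[(H2)] We have $0<w^\pm<\sqrt{p'(\rho^\pm)}$, $\rho^+\neq\rho^-$, and
$$[\rho w]=0\,,\qquad[\bu_\tau]=0\,,\qquad[p(\rho)+\rho w^2]=0\,,\qquad[F'(\rho)+\tfrac12w^2]=0\,.$$
\end{itemize}
These are the jump conditions of \cite[\S~3.3]{BC}. Let $j$, $\Pi$ and $B$ be the common values of $\rho w$, $p+\rho w^2$ and $F'+\frac12w^2$. They are functions on $\Sigma$. By (H2), the function
$$\Psi(\varrho):=F(\varrho)-\frac{j^2}{2\varrho}-B\varrho+\Pi$$
vanishes with its derivative at $\rho^\pm$, and $\Psi''(\rho^\pm)=F''(\rho^\pm)-j^2/(\rho^\pm)^3>0$. Our last assumption is the existence of an interior profile.
\begin{itemize}
\item[(H3)] At each point of $\Sigma$, $\Psi$ is positive strictly between $\rho^-$ and $\rho^+$.
\end{itemize}
It holds for instance for a van der Waals fluid near the Maxwell densities, when $j$ is small. It provides a strictly monotone solution $R(Z)$, unique up to translation, of
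\begin{equation}\label{eq:profile}
\tfrac12K(R)\,R'^2=\Psi(R)\,,\qquad R(\pm\infty)=\rho^\pm\,.
\end{equation}
Near $\Gamma_t$, we denote by $z$ the signed distance, by $y$ the label of the nearest point of $\Gamma_t$, and by $\beta(z)$ a cutoff equal to $1$ near $z=0$.

\begin{theorem}\label{thm:main}
There are integers $s>d/2+1$ and $m$, depending only on $d$, with the following property. Assume {\rm(H1)-(H2)-(H3)} and let $N\geq2m$. For all small $\eps>0$ there is a smooth pair $(\rho^a,\bu^a)$ on $[0,T]\times\R^d$, equal to $(\rho_\infty,0)$ outside a fixed compact set, such that for all data in $(\rho_\infty,0)+H^\infty$ with
$$\|(\rho^\eps-\rho^a,\bu^\eps-\bu^a)_{|t=0}\|_{H^{s+1}}\leq\eps^N\,,$$
the solution of {\rm(EK)} exists on $[0,T]$ and satisfies
$$\sup_{[0,T]}\|(\rho^\eps-\rho^a,\bu^\eps-\bu^a)\|_{H^s}\leq\eps^{N-m}\,.$$
Its vorticity is bounded independently of $\eps$. For a smooth family $R(t,y,Z)$ of solutions of \eqref{eq:profile}, evaluated at $Z=z/\eps$, we have uniformly on each side of $\Sigma$
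$$\rho^\eps=\rho+\beta(z)\,(R-\rho^\pm)+O(\eps)\,,\qquad\bu^\eps=\bu+\beta(z)\,(j/R-w^\pm)\,\bnu+O(\eps)\,.$$
In particular, $(\rho^\eps-\rho,\bu^\eps-\bu)$ is $O(\eps^{1/q})$ in $L^\infty(0,T;L^q)$ for $2\leq q\leq\infty$.
\end{theorem}

\begin{remark}{\rm
The assumptions allow droplets and bubbles of any analytic shape, with nonzero vorticity at the front. Let $F$ be analytic, and let (H2)-(H3) hold for a planar front with flux $j_0$. The last two jump conditions determine $\rho^\pm$ as functions of $j$ near $j_0$. Choose a connected analytic $\Sigma$, and on it any analytic $\bu_\tau$ and $j\approx j_0$. This gives noncharacteristic Cauchy data on both sides of $\Sigma$, to which the Cauchy--Kovalevskaya theorem applies. Extending the values at $t=0$ smoothly and using the finite speed of propagation, we get (H1) for a short time.}
\end{remark}

\begin{remark}{\rm
The theorem concerns prepared data, as is usual for interior layers. It says nothing about static interfaces ($j=0$), about nonisothermal fluids, or about what happens once the sharp solution has broken down.}
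\end{remark}

\subsection{Layer functions}

We label the points of $\Gamma_t$ by $y\in\Gamma_0$ so that they move with velocity $\bu_\tau+\sigma\bnu$. The velocity $\bV$ of the points with fixed coordinates $(y,z)$ then satisfies $\bu^\pm-\bV=w^\pm\bnu$ on $\Sigma$. Interpolating between this field and $\bu$, we extend $\bV$ to a smooth, compactly supported field. We set
$$X:=\partial_t+\bV\cdot\nabla\,,\quad\dot f:=Xf\,,\quad\kappa:=\nabla\cdot\bV\,,\quad\ba:=\bu-\bV\,,\quad D_t:=X+\ba\cdot\nabla\,.$$
By (H1)-(H2) this can be done in such a way that, for some \emph{collar} $\{|z|<4z_0\}$ with $z_0<1/8$,
\begin{equation}\label{eq:collar}
|\ba|^2<\rho F''(\rho)\ \mbox{ everywhere},\qquad Xy=Xz=0\ \mbox{ and }\ \ba\cdot\nabla z\geq c>0\ \mbox{ in the collar}.
\end{equation}
We take $\beta$ even, nonincreasing in $|z|$, equal to $1$ for $|z|\leq z_0$ and to $0$ for $|z|\geq2z_0$. Let $\beta_1(z)\in[0,1]$ be supported in the collar and equal to $1$ for $|z|\leq3z_0$. We define
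$$\bn:=\beta\nabla z\,,\qquad w:=1+\beta_1\,(\ba\cdot\nabla z-1)>0\,,\qquad M:=I+(w-1)\,\bn\otimes\bn\,.$$
The matrix $M$ is invertible. Our conventions are $(\nabla\bu)_{ik}=\partial_iu_k$ and $\omega:=\curl\bu:=(\nabla\bu)^T-\nabla\bu$, so that $\bv\cdot\nabla\bu=(\nabla\bu)\bv+\omega\bv$. We also need the weights
$$\ell:=(\tilde z^2+\eps^2)^{1/2}\,,\qquad\kk:=\eps/\ell^2\,,$$
where $\tilde z$ is a smooth increasing modification of $|z|$, equal to $|z|$ for $|z|\leq2z_0$, and to $3z_0$ for $|z|\geq3z_0$ and off the collar. Note that $X\ell=0$ and $\int\kk\,\dif z\lesssim1$. Here and below, $\lesssim$ hides constants independent of $t$ and of the small parameter $\eps$, and $\|\cdot\|$ is the $L^2(\R^d)$ norm.

A \emph{profile} is a smooth function of $Z\in\R$ and of parameters whose $Z$-derivative is rapidly decreasing, together with all its derivatives. We denote by $\cA$ the set of families
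$$f={\sf f}_0(\eps,t,x)+{\sf f}(\eps,t,x,z/\eps)\,,$$
where ${\sf f}_0$ is smooth and independent of $x$ for large $|x|$, ${\sf f}$ is a profile compactly supported in the collar, and both are smooth up to $\eps=0$. Such an $f$ has a piecewise smooth \emph{outer limit} $f_\out=\lim_{\eps\to0}f$. It also has an \emph{inner limit} $f_\inn(t,y,Z)=\lim_{\eps\to0}f(t,y,\eps Z)$, which is a profile with $f_\inn(\pm\infty)=f_\out^\pm$. We denote by $\cB$ the set of $g$ such that $\eps g\in\cA$ and $(\eps g)_\out=0$, and we set $g_\sing:=(\eps g)_\inn$. A smooth vector field $\mathsf T$ is \emph{tangential} if $\mathsf Tz=0$ near $\Sigma$. The notation $\cA\cdot(f_1,f_2,\dots)$ stands for a linear combination with coefficients in $\cA$.

\begin{lemma}\label{lem:calc}
{\rm(i)} $\cA$ is an algebra, stable under composition with smooth functions and under $\eps\partial_t$, $\eps\nabla$. Tangential fields preserve $\cA$ and $\cB$. For $f\in\cA$ we have $|\partial_{t,x}^\gamma f|\lesssim\ell^{-|\gamma|}$ and $\partial_{t,x}f\in\cB$, with $(\nabla f)_\sing=\bnu\,\partial_Zf_\inn$.

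{\rm(ii)} Any pair $(f_\out,f_\inn)$ with $f_\inn(\pm\infty)=f_\out^\pm$ comes from some $f\in\cA$, which is unique modulo $\eps\cA$.

{\rm(iii)} If $g\in\cB$, then $g_\sing$ is rapidly decreasing and $g-\eps^{-1}\beta g_\sing(t,y,z/\eps)\in\cA$. Hence $|g|\lesssim1+\kk$, and $g\in\cA$ if $g_\sing=0$. If moreover $g_\out=0$, then $g\in\eps\cB$.
\end{lemma}

\begin{proof}
Item (i) is the chain rule. Let $\vartheta$ be smooth, equal to $0$ on $\R^-$ and to $1$ on $[1,+\infty)$. A profile is a combination of $\vartheta(Z)$ and $\vartheta(-Z)$ plus a rapidly decreasing function. We apply Taylor's formula in $\eps$, and in $z=\eps Z$ for the rapidly decreasing part. This gives, modulo $\eps\cA$,
\begin{equation}\label{eq:repr}
f=f_\out\,\vartheta(|Z|)+\beta(z)\big(f_\inn(Z)-f_\inn(\pm\infty)\,\vartheta(|Z|)\big)\,,\qquad Z=z/\eps\,,\quad\pm=\sgn Z\,,
\end{equation}
with $\vartheta(|Z|):=1$ off the collar. Conversely, \eqref{eq:repr} defines an element of $\cA$ with the prescribed limits. This proves (ii), and (iii) follows by applying (ii) to $\eps g$.
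\end{proof}

The linearization of $\mu^\eps$ at $\rho$ is the operator
$$L:=-\eps^2\nabla\cdot K(\rho)\nabla+W\,,\qquad W:=F''-\eps^2\big(K'\Delta\rho+\tfrac12K''|\nabla\rho|^2\big)\,.$$
If $\rho\in\cA$ has inner limit $R$, the inner limit of $L$ is $L_\inn=-\partial_ZK(R)\partial_Z+W_\inn$. We set $\cL:=L_\inn-j^2/R^3$ and $\alpha:=R''/R'$.

\begin{lemma}\label{lem:ode}
The functions $R$ and $\alpha$ are profiles, $\alpha(\pm\infty)=\mp(\Psi''/K)^{1/2}(\rho^\pm)$, and
\begin{equation}\label{eq:fact}
\cL=-(\partial_Z+\alpha)\,K(R)\,(\partial_Z-\alpha)\,.
\end{equation}
For any profile ${\sf g}$, the equation $(\partial_Z-\alpha){\sf f}={\sf g}$ is solved by a profile, which is rapidly decreasing if ${\sf g}$ is. The equation $\cL{\sf f}={\sf g}$ is solved by a profile if $\int{\sf g}R'\,\dif Z=0$.
\end{lemma}

\begin{proof}
Equation \eqref{eq:profile} reads $R'=\Upsilon(t,y,R)$, where $\Upsilon$ is smooth with simple zeros at $\rho^\pm$. So $R$ converges exponentially with all its derivatives, and so does $\alpha=\partial_R\Upsilon$. Differentiating $KR''+\frac12K'R'^2=\Psi'(R)$ gives $\cL R'=0$, which is equivalent to \eqref{eq:fact}. The first equation is solved by $R'\int_0^Z{\sf g}/R'$. Under the orthogonality condition, $-(\partial_Z+\alpha){\sf f}={\sf g}$ is solved by $(1/R')\int_Z^{+\infty}{\sf g}R'=-(1/R')\int_{-\infty}^Z{\sf g}R'$. For large $|Z|$ these formulas have kernels $\exp(\pm\int_{Z'}^Z\alpha)$ that decay exponentially in $|Z-Z'|$. Taking $Z-Z'$ as the variable of integration and differentiating, we see that they define profiles. The limits are $-{\sf g}/\alpha$ at $\pm\infty$.
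\end{proof}

\subsection{Linearized problem and surface waves}\label{ss:lbvp}

We write perturbations $(r,\bv)$ of the sharp solution in terms of a potential $\phi$ and a vortical part $\bA$:
\begin{equation}\label{eq:weber}
\bv:=\nabla\phi+\bA\,,\quad r:=-\frac{D_t\phi}{F''(\rho)}\,,\quad\bmm:=\rho\bv+r\ba\,,\quad b:=\ba\cdot\bv+F''(\rho)r=\ba\cdot\bA-\dot\phi\,.
\end{equation}
With $\lambda:=\rho^+\rho^-/j$, the linear problem that we shall meet is
$$
\mbox{(LBVP)}\quad\left\{\begin{array}{llll}
\dot r+\kappa r+\nabla\cdot\bmm=f_1&\mbox{off }\Sigma\,,\quad&\bmm^\pm\cdot\bnu-\lambda b^\mp=c^\pm[\phi]+g^\pm&\mbox{on }\Sigma\,,\\[3pt]
D_t\bA+(\nabla\bu)\bA+\omega\bv=\bff_2&\mbox{off }\Sigma\,,&[M\bA]={\bf c}\,[\phi]+\bg&\mbox{on }\Sigma\,,
\end{array}\right.
$$
where $c^\pm$ and ${\bf c}$ are smooth coefficients. Since $D_t\nabla\phi+(\nabla\bu)\nabla\phi=\nabla D_t\phi$, the interior equations say that $(r,\bv)$ solves the linearized Euler equations with source $(f_1,\bff_2)$. We show in Proposition \ref{prop:lbvp} that (LBVP) has a piecewise smooth, compactly supported solution for all such data.

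\begin{remark}{\rm
For a planar front between constant states, with sound speeds $c_\pm$, the homogeneous problem has decaying solutions with $\bA=0$, frequency $\tau$ and wave vector $\eta$ when
$$w^+w^-\prod_\pm\big((c_\pm^2-(w^\pm)^2)|\eta|^2-\tau^2\big)^{1/2}=c_+c_-\tau^2\,.$$
These are the surface waves of \cite{B98,BC}. When $\omega\neq0$, they act as a source for $\bA$.}
\end{remark}

\subsection{Derivation of approximate solutions}

\begin{proposition}\label{prop:approx}
For every $N$ there is $(\rho^a,\bu^a)\in\cA$, equal to $(\rho_\infty,0)$ outside a fixed compact set, which solves {\rm(EK)} up to a residual in $\eps^N\cA$. Its outer limit is $(\rho,\bu)$ and its inner limit is $(R,\bu_\tau+(\sigma+j/R)\bnu)$, for a smooth family $R$ of solutions of \eqref{eq:profile}.
\end{proposition}

\begin{proof}
The residual $E$ of any pair in $\cA$ belongs to $\cB$. Let us write $\rho$, $\bu$, $\mu$ for inner limits in the next formula, and $w=\partial_tz+\bu\cdot\nabla z$. Then
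\begin{equation}\label{eq:Esing}
E_\sing=\big(\partial_Z(\rho w)\,,\ w\,\partial_Z\bu+\nabla z\,\partial_Z\mu\big)\,.
\end{equation}
For a pair with the stated limits we have $w=j/R$ and $\mu+\frac12w^2=B$. So $E_\sing=0$ and $E_\out=0$, whence $E\in\eps\cB$.

Assume that $E=\eps^kf$ with $f\in\cB$ and $k\geq1$. For $h=h(t,y)$ and $(\tilde r,\tilde\bv)\in\cA$ to be chosen, set $\bxi:=h\bn$ and $\Xi(t,x):=(t,x+\eps^k\bxi)$. We define a new pair by
$$(\rho^{\rm new},\bu^{\rm new})\circ\Xi=(\rho^a,\bu^a)+\eps^k(\tilde r,\tilde\bv)\,.$$
Since $(z\circ\Xi^{\pm1}-z)/\eps$ is smooth, composition with $\Xi^{\pm1}$ preserves $\cA$ and $\cB$. The new pair has the same limits as the old one, except that $R(Z)$ becomes $R(Z-h)$ when $k=1$. By the chain rule and Taylor's formula,
$$E^{\rm new}\circ\Xi=\eps^k(f+E')\quad\mbox{modulo }\eps^{2k}\cB\,.$$
Here $E'\in\cB$ is the first variation of the residual when the unknowns vary by $(\tilde r,\tilde\bv)$ and each derivative $\partial$ varies by $-\partial\bxi\cdot\nabla$. By Lemma \ref{lem:calc} it suffices to cancel $(f+E')_\out$ and $(f+E')_\sing$.

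The outer limit of $E'$ is the linearized Euler operator applied to the good unknown
$$(r,\bv):=(\tilde r,\tilde\bv)_\out-\bxi\cdot\nabla(\rho,\bu)\,.$$
In \eqref{eq:Esing}, $\nabla z$ varies by the tangential vector $-\nabla h$, so that $|\nabla z|$ does not vary, and $w$ varies by $\varpi:=\tilde\bv_\inn\cdot\bnu-\dot h$. Put $\varrho:=\tilde r_\inn$. Using $\partial_Z\mu=-w\partial_Zw$, we find that the mass, normal and tangential components of $E'_\sing$ are
$$\partial_Z(R\varpi+w\varrho)\,,\qquad\partial_Z(w\varpi+L_\inn\varrho)\,,\qquad w\,\partial_Z(\tilde\bv_{\inn,\tau}+w\nabla h)\,.$$
We thus have to solve
\begin{equation}\label{eq:inner}
R\varpi+w\varrho=\iota+{\sf g}_1\,,\qquad w\varpi+L_\inn\varrho={\sf b}+{\sf g}_2\,,\qquad\tilde\bv_{\inn,\tau}+w\nabla h={\sf c}+{\sf g}_3\,,
\end{equation}
where the ${\sf g}_i$ are known profiles and $\iota$, ${\sf b}$, ${\sf c}$ are free functions of $(t,y)$. Eliminating $\varpi$ gives $\cL\varrho={\sf b}-j\iota/R^2$ plus a known profile. By Lemma \ref{lem:ode} this is solvable when $[\rho]{\sf b}+[w]\iota$ takes a known value. As $-[\rho]/[w]=\lambda$, this prescribes $\iota-\lambda{\sf b}$.

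It remains to match the limits at $Z=\pm\infty$ with the outer traces. The map $(\varrho,\varpi)\mapsto(\rho^\pm\varpi+w^\pm\varrho,w^\pm\varpi+F''(\rho^\pm)\varrho)$ is invertible by (H2). So it is enough to match the three left-hand sides in \eqref{eq:inner}. Let $O(h)$ denote the product of $h$ by a smooth coefficient. Evaluated on the outer traces, these three quantities are
$$\iota^\pm=\bmm^\pm\cdot\bnu-\rho^\pm\dot h+O(h)\,,\quad{\sf b}^\pm=b^\pm-w^\pm\dot h+O(h)\,,\quad{\sf c}^\pm=\bv^\pm_\tau+w^\pm\nabla h+O(h)\,.$$
Suitable $\iota,{\sf b},{\sf c}$ exist if and only if $\iota^\pm-\lambda{\sf b}^\mp$, $[{\sf b}]$ and $[{\sf c}]$ take certain known values.

We look for $(r,\bv)$ in the form \eqref{eq:weber}, with $h:=-[\phi]/[w]$. Since $\lambda w^\mp=\rho^\pm$, all derivatives of $h$ drop out:
$$\iota^\pm-\lambda{\sf b}^\mp=\bmm^\pm\cdot\bnu-\lambda b^\mp+O(h)\,,\qquad[{\sf b}]=[w\bA\cdot\bnu]+O(h)\,,\qquad[{\sf c}]=[\bA_\tau]+O(h)\,.$$
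The outer problem is therefore (LBVP). Proposition \ref{prop:lbvp} gives $h$ and the outer limit of $(\tilde r,\tilde\bv)$, then \eqref{eq:inner} gives the inner limit, and Lemma \ref{lem:calc} gives $(\tilde r,\tilde\bv)$. We get $E^{\rm new}\in\eps^{k+1}\cB\subset\eps^k\cA$, and conclude by induction.
\end{proof}

\section{Stability of diffuse phase boundaries}\label{s:stab}

\subsection{Sound waves \emph{versus} vorticity waves}\label{ss:wake}

In this subsection $\bu\in\cA$ is any vector field such that $D_tz\geq c>0$ in the collar, with $D_t=\partial_t+\bu\cdot\nabla$. Functions are smooth in time with values in $H^\infty$. They may be vector valued, and the constants do not depend on the number of components when matrices are measured in operator norm.

Let $1=\sum_{n\geq0}\theta_n$ be a dyadic partition of unity in the variable $\ell$, so that $\ell\simeq2^{-n}$ on the support of $\theta_n$. It is finite for each $\eps$. We set
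$$\|S\|_\ell:=\|S\|+\|\ell\nabla S\|\,.$$
Multiplication by elements of $\cA$ is bounded for this norm. We denote by $H^n_\eps$ the Sobolev spaces built on $\eps\nabla$.

\begin{lemma}\label{lem:smooth}
Let $\psi_0$ satisfy $\|\psi_0\|_{H^1}+\|\dot\psi_0\|_{H^{-1}_\eps}\leq\cN$. Let $\psi:=\sum\theta_nJ_n\psi_0$, where $J_n$ is a mollifier whose radius is a small multiple of $2^{-n}$. Then
$$\|\psi\|\lesssim\|\psi_0\|\,,\qquad\|(\psi-\psi_0)/\ell\|+\|\nabla\psi\|_\ell+\|\dot\psi\|_\ell\lesssim\cN\,.$$
\end{lemma}

\begin{proof}
Write $\dot\psi_0=f_0+\eps\nabla\cdot f_1$ with $\|f_0\|+\|f_1\|\lesssim\cN$. We have
$$\nabla\psi=\sum\theta_nJ_n\nabla\psi_0+\nabla\theta_n\,(J_n\psi_0-\psi_0)\,,\qquad\dot\psi=\sum\theta_n\big(J_n\dot\psi_0+\bV\cdot J_n\nabla\psi_0-J_n(\bV\cdot\nabla\psi_0)\big)\,.$$
The operators $J_n$, $2^{-n}\nabla J_n$ and $\eps\nabla J_n$ are uniformly bounded on $L^2$, and $2^n(J_n\psi_0-\psi_0)$ is controlled by $\nabla\psi_0$. These estimates are local to regions $\ell\simeq2^{-n}$, which have bounded overlap.
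\end{proof}

On a time interval $[0,t]$, let $|f|_z$ be the $L^2$ norm of $f$ on the space-time level set of $z$, for $|z|\leq3z_0$. We set
$$\|f\|_\YY:=\sup_{[0,t]}\|f\|+\sup_z|f|_z\,,\qquad\|S\|_\SSS:=\inf\Big\{\|S_1\|_{L^2_{t,x}}+\int|S_2|_z\,\dif z\ ;\ S=S_1+S_2\Big\}\,,$$
where $S_2$ vanishes for $|z|>3z_0$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:dual}
\iint|f||S|\lesssim\|f\|_\YY\|S\|_\SSS\,,\qquad\|\kk f\|_\SSS\lesssim\|f\|_\YY\,,\qquad\|\theta_nS\|_\SSS\lesssim2^{-n/2}\|\theta_nS\|_{L^2_{t,x}}\,.
\end{equation}

\begin{lemma}\label{lem:transport}
If $|D_tf|\lesssim(1+\kk)|f|+|S|+|S'|$ with $\|S'\|\lesssim\|f\|$ at each time, then $\|f\|_\YY\lesssim\|f(0)\|+\|S\|_\SSS$.
\end{lemma}

\begin{proof}
The weight $\Theta:=\exp(-\Lambda\beta(z)\arctan(z/\eps))$ is bounded above and below, and
\begin{equation}\label{eq:ghost}
D_t\Theta\leq(C_\Lambda-c\Lambda\kk)\,\Theta\,.
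\end{equation}
For $|z_*|\leq3z_0$, multiply it by $1+\beta_1(z){\bf 1}_{z<z_*}$ and call the product $\Theta_*$. Recall that $|\nabla\bu|\lesssim1+\kk$. For large $\Lambda$ we get
$$\frac{\dif}{\dif t}\int\Theta_*|f|^2+c\int_{z=z_*}|f|^2\lesssim\|f\|^2+\int|S||f|\,.$$
The claim follows from Gronwall's lemma and \eqref{eq:dual}.
\end{proof}

We now come to the key estimate. One should think of $(\varrho,\bp)$ as a sound wave and of $\bB$ as the vortical velocity that it generates. No boundary condition on the sound wave is used, so that it may be a surface wave.

\begin{proposition}\label{prop:wake}
Let $c_0,\dots,c_4\in\cA$. Assume that $\bp$, $\varrho$, $\bB$, $S$ and a continuous function $\cN(t)$ satisfy, at each time,
\begin{gather}
\|\bp\|+\|\varrho\|+\|\bB\|+\|\ell\curl\bp\|+\|\ell\,(\nabla\cdot\bp+D_t\varrho+c_0\nabla\bB)\|\lesssim\cN\,,\label{eq:W1}\\
\|D_t\bB-c_1\bB-c_2\bp\|_\ell+\|S\|_\ell\lesssim\cN\,.\label{eq:W2}
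\end{gather}
Set $\cI(t)^2:=\|\bB(0)\|_{H^1}^2+\cN(0)^2+\int_0^t\cN^2$. Then $\|\bB\|_\YY\lesssim\cI(t)$ and
\begin{equation}\label{eq:wake}
\Big|\int_0^t\!\!\int\nabla\bB\cdot(c_3\bB+c_4\bp+S)\Big|\lesssim\cI(t)\,\big(\cI(t)+\cN(t)\big)\,.
\end{equation}
\end{proposition}

\begin{proof}
The first estimate follows from Lemma \ref{lem:transport}, since $\|D_t\bB\|\lesssim\cN$. We prove \eqref{eq:wake} in three steps.

\emph{Step 1. Frequencies above $1/\ell$ do not resonate with the transport.} We claim that
\begin{equation}\label{eq:split}
\bp=D_t\bg+\cK\bB+S_0\,,\qquad\|\bg/\ell\|+\|\nabla\bg\|+\|S_0\|_\ell\lesssim\cN\,,
\end{equation}
where $\cK=\cK(t)$ is a linear operator such that
\begin{equation}\label{eq:K}
\|\cK f\|\lesssim\|f\|\,,\qquad\|\cK f/\ell\|+\|\nabla\cK f\|\lesssim\|\nabla f\|\,.
\end{equation}
Let $\cG_n:=(4^n-\Delta)^{-1}$. The operators $4^n\cG_n$ and $2^n\nabla\cG_n$ are uniformly bounded from $L^2$ to $H^1_{2^{-n}}$. Let $\theta_n'$ be a slightly wider cutoff, equal to $1$ on the support of $\theta_n$. Then
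$$\theta_n\bp=\theta_n'\,\cG_n\big(4^n\theta_n\bp-\nabla\nabla\cdot(\theta_n\bp)-\nabla\cdot\curl(\theta_n\bp)\big)\,.$$
Let $\cN_n$ be the left-hand side of \eqref{eq:W1} restricted to the support of $\theta_n$, so that $\sum\cN_n^2\lesssim\cN^2$. Both $\curl(\theta_n\bp)$ and $\nabla\cdot(\theta_n\bp)+D_t(\theta_n\varrho)+\theta_nc_0\nabla\bB$ are $O(2^n\cN_n)$ in $L^2$. Hence
$$\theta_n\bp=\theta_n'\nabla\cG_nD_t(\theta_n\varrho)+\theta_n'\nabla\cG_n(\theta_nc_0\nabla\bB)$$
up to a term of size $\cN_n$ in $H^1_{2^{-n}}$, supported where $\ell\simeq2^{-n}$. Commuting $D_t$ with $\theta_n'\nabla\cG_n$ produces a term of the same kind. Indeed, $|D_t\theta_n'|\lesssim2^n$. Moreover $\bu$ may be cut off to a field $\bu_n$ with $|\nabla^i\bu_n|\lesssim2^{ni}$, and then $[\bu_n\cdot\nabla,\cG_n]=\cG_n[\bu_n\cdot\nabla,\Delta]\cG_n$ with $\|[\bu_n\cdot\nabla,\Delta]\cG_nf\|\lesssim2^n\|f\|$. Summing over $n$ gives \eqref{eq:split} with
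$$\bg:=\sum\theta_n'\nabla\cG_n(\theta_n\varrho)\,,\qquad\cK f:=\sum\theta_n'\nabla\cG_n(\theta_nc_0\nabla f)\,.$$
The second bound in \eqref{eq:K} is immediate. For the first one, write $\theta_nc_0\nabla f=\nabla(\theta_nc_0f)-\nabla(\theta_nc_0)f$.

\emph{Step 2. Reduction to wakes.} Set $\bC:=\bB-c_2\bg$, $\bg':=c_4\bg$, $\cK_1:=c_1+c_2\cK$ and $\cK_2:=c_3+c_4\cK$. The operators $\cK_i$ are bounded on $L^2$, and
\begin{equation}\label{eq:Ki}
|\nabla\cK_if|\lesssim\kk|f|+|S'|\qquad\mbox{with}\quad\|S'\|\lesssim\|f\|_{H^1}\,.
\end{equation}
By \eqref{eq:split} and Lemma \ref{lem:calc}, we have $\|c\,\bg\|_{H^1}+\|(\partial_{t,x}c)\,\bg\|_\ell\lesssim\cN$ for all $c\in\cA$. Therefore
$$D_t\bC=\cK_1\bC+S_1\,,\qquad c_3\bB+c_4\bp+S=D_t\bg'+\cK_2\bC+S_2\,,\qquad\|S_1\|_\ell+\|S_2\|_\ell\lesssim\cN\,.$$
In particular $\|D_t\bC\|\lesssim\cN$ and $\|\bC(t)\|\lesssim\cI(t)$. Replacing $\nabla\bB$ by $\nabla\bC$ in \eqref{eq:wake} costs $O(\int\cN^2)$. Two integrations by parts give, for each component,
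$$\iint\partial_i\bC\,D_t\bg'=-\Big[\int\bC\,\partial_i\bg'\Big]_0^t+\iint D_t\bC\,\partial_i\bg'+\iint\big(\partial_i\bu\cdot\nabla\bC-(\nabla\cdot\bu)\,\partial_i\bC\big)\,\bg'\,.$$
The first two terms are $O(\cI(\cI+\cN))$. The last one can be absorbed into $\iint\nabla\bC\cdot S_2$, because $\|\nabla\bu\otimes\bg'\|_\ell\lesssim\cN$. It remains to bound $\iint\nabla\bC\cdot(\cK_2\bC+S_2)$.

\emph{Step 3. Wakes shed at different scales are almost orthogonal.} Write $\bC=\sum\bC_n$, where
$$D_t\bC_n=\cK_1\bC_n+\theta_nS_1\,,\qquad\bC_0(0)=\bC(0)\,,\qquad\bC_n(0)=0\ \mbox{ for }n\geq1\,.$$
Let $\gamma_n^2$ be the space-time integral of $\sum_i|S_i|^2+\ell^2|\nabla S_i|^2$ over the support of $\theta_n$, to which we add $\|\bC(0)\|_{H^1}^2$ if $n=0$. Then $\sum\gamma_n^2\lesssim\cI^2$. We apply Lemma \ref{lem:transport} first to $\bC_n$, then to the pair $(\bC_n,\nabla\bC_n)$. By \eqref{eq:dual} and \eqref{eq:Ki} we obtain
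$$\|\bC_n\|_\YY\lesssim2^{-n/2}\gamma_n\,,\qquad\|\nabla\bC_n\|_\YY\lesssim2^{n/2}\gamma_n\,.$$
Similarly $\cK_2\bC+S_2=\sum H_n$, where $H_n:=\cK_2\bC_n+\theta_nS_2$ satisfies
$$\|H_n\|_\SSS\lesssim2^{-n/2}\gamma_n\,,\qquad\|\nabla H_n\|_\SSS\lesssim2^{n/2}\gamma_n\,.$$
In $\iint\nabla\bC_n\cdot H_{n'}$ we let the derivative act on the factor with the smaller index. By \eqref{eq:dual}, this integral is $O(2^{-|n-n'|/2}\gamma_n\gamma_{n'})$. The sum over $n$ and $n'$ is $O(\cI^2)$.
\end{proof}

\subsection{Linear estimates}\label{ss:lin}

From now on $(\rho,\bu)$ stands for the approximate solution of Proposition \ref{prop:approx}, and $\ba,w,M,\omega,L,W$ are computed from it. The inner limits of $\ba$ and $w$ are $(j/R)\bnu$ and $j/R$. Since $\partial_Z\bu_\inn$ is normal, Lemma \ref{lem:calc} shows that $\omega\in\cA$. The linearized system is
\begin{equation}\label{eq:lin}
\partial_tr+\nabla\cdot(\rho\bv+r\bu)=f_1\,,\qquad D_t\bv+\bv\cdot\nabla\bu+\nabla Lr=\bff_2\,.
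\end{equation}

\begin{proposition}\label{prop:lin}
If $(r,\bv)$ is an $H^\infty$ solution of \eqref{eq:lin} on $[0,t_1]\subset[0,T]$, and $f:=(f_1,\bff_2)$, then
$$\sup_{[0,t_1]}\big(\|r\|_{H^1_\eps}+\|\bv\|\big)\lesssim\eps^{-2}\Big(\|(r,\bv)(0)\|_{H^1}+\sup_{[0,t_1]}\|f\|_{H^1}\Big)\,.$$
\end{proposition}

The proof occupies the rest of this subsection. Define $\phi$ by $D_t\phi=-Lr$ and $\phi(0)=0$. Set $\bA:=\bv-\nabla\phi$, $\bmm:=\rho\bv+r\ba$ and $b:=\ba\cdot\bv+Lr$. Then
\begin{gather}
\dot r+\kappa r+\nabla\cdot\bmm=f_1\,,\qquad\dot\bv+\nabla b+(\curl\bv)\,\ba+(\nabla\bV+\omega)\bv=\bff_2\,,\label{eq:ham}\\
\dot\phi=\ba\cdot\bA-b\,,\qquad D_t\bA+(\nabla\bu)\bA+\omega\bv=\bff_2\,.\label{eq:phiA}
\end{gather}
The second variation of the energy in the moving frame is
\begin{equation}\label{eq:q}
q:=\int\rho|\bv|^2+2r\,\ba\cdot\bv+Wr^2+K|\eps\nabla r|^2\,.
\end{equation}
Its polar form pairs $(r,\bv)$ with $(r',\bv')$ as $\int br'+\bmm\cdot\bv'$.

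Let $P:=W-|\ba|^2/\rho$. By \eqref{eq:collar}, $P_\out$ is positive. By Lemmas \ref{lem:calc} and \ref{lem:ode}, there is $\bal\in\cA$ with $\bal_\inn=\alpha\bnu$ and $\bal_\out=-\sgn(z)(P/K)_\out^{1/2}\,\bn$. Set
$$\bs:=\eps\nabla r-\bal r\,,\qquad Q:=P-\eps\nabla\cdot(K\bal)-K|\bal|^2\,.$$
Then
\begin{equation}\label{eq:qfact}
q=\int\frac{|\bmm|^2}{\rho}+K|\bs|^2+Qr^2\,,\qquad b=\frac{\ba\cdot\bmm}{\rho}-\eps\nabla\cdot(K\bs)-K\bal\cdot\bs+Qr\,.
\end{equation}
By \eqref{eq:fact} we have $Q_\inn=0$. Hence $Q-Q_0\in\eps\cA$, where $Q_0:=(1-\beta^2)P_\out\geq0$. Note that $|\dot Q_0|\lesssim Q_0$, since $X\beta=0$. We shall estimate
$$\cN^2:=\|\bmm\|^2+\|\bs\|^2+\int Q_0r^2+\eps\|r\|^2+\|\phi\|^2+\|\bA\|^2+\sup_{[0,t_1]}\|f\|_{H^1}^2\,.$$
By \eqref{eq:phiA} and \eqref{eq:qfact},
\begin{equation}\label{eq:phi}
\|\phi\|_{H^1_\eps}+\|\dot\phi\|_{H^{-1}_\eps}\lesssim\cN\,,\qquad\mbox{hence}\qquad\|\phi(t)\|^2\lesssim\int_0^t\cN^2\,.
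\end{equation}
The quantity $\cN$ does not control $\|r\|$ uniformly, because a displacement of the interface produces a multiple of $e:=\eps^{-1}\beta(z)R'(z/\eps)\in\cB$. The next lemma isolates this displacement.

\begin{lemma}\label{lem:psi}
There is a function $\psi$ such that $\tilde r:=r-\psi e$ and $\tilde\phi:=\phi-w\psi$ satisfy
$$\|\psi\|\lesssim\|\phi\|\,,\qquad\|\nabla\psi\|_\ell+\|\dot\psi\|_\ell+\|\tilde r\|+\|\nabla\tilde\phi\|+\|\dot{\tilde\phi}\|_{H^{-1}_\eps}\lesssim\cN\,.$$
\end{lemma}

\begin{proof}
Define $h(t,y)$ by requiring that $r^\perp:=r-he$ have zero mean on $|z|<\eps$. Then $\|h\|_{L^2(\Gamma_0)}\lesssim\eps^{1/2}\|r\|\leq\cN$. Let $\alpha_z:=\bal\cdot\nabla z$. Since $(\eps\partial_z-\alpha_z)e$ has no singular part,
$$\eps\partial_zr^\perp-\alpha_zr^\perp=\bs\cdot\nabla z+O(|h|)\,.$$
On the interval where $\beta\geq1/2$, we have $\sgn(z)\alpha_z\leq-c$ for $|z|\geq C\eps$. Duhamel's formula from $z=0$ thus has a kernel bounded by $C\eps^{-1}e^{-c|z-z'|/\eps}$. Young's inequality bounds the inhomogeneous part in $L^2$, and the mean value condition bounds the homogeneous part. Where $\beta<1/2$, $Q_0$ is bounded below and $e$ is bounded. Therefore $\|r^\perp\|\lesssim\cN$.

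We have $\rho\nabla\phi=\bmm-\rho\bA-r\ba$, and the inner limit of $\ba$ is normal. It follows that, in $L^2(|z|\leq3z_0)$,
\begin{equation}\label{eq:gradphi}
\|\nabla_y\phi\|+\|g\|\lesssim\cN\,,\qquad g:=\partial_z\phi+hew/\rho\,.
\end{equation}
Let $\chi\geq0$ be smooth, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. For $|z|\leq2z_0$ and at fixed $(t,y)$, define
$$\cR\phi(z):=\int\chi\Big(\frac{z'}{\ell(z)}\Big)\partial_z\phi(z')\,\dif z'\,,\quad{\sf d}(z):=-\int\chi\Big(\frac{z'}{\ell(z)}\Big)\frac{ew}{\rho}(z')\,\dif z'\,,\quad\psi_0:=\beta\,\frac{\cR\phi}{{\sf d}}\,.$$
Since $e$ has a constant sign and $\ell\geq\eps$, we have $|{\sf d}|\simeq1$. Also $\dot{\sf d}$, $\nabla_y{\sf d}$ and $\ell\partial_z{\sf d}$ are bounded. By Hardy's inequality, the averaging operator ${\mathcal M}f(z):=\ell^{-1}\int_{|z'|\leq\ell}|f|\,\dif z'$ is uniformly bounded on $L^2$.

After an integration by parts, $\cR$ has the kernel $-\ell^{-1}\chi'(z'/\ell)$. This kernel and its image by $\eps\partial_{z'}$ are dominated by the kernel of ${\mathcal M}$. So $\phi\mapsto\psi_0$ is bounded on $L^2$ and, by duality, on $H^{-1}_\eps$. As $\cR$ commutes with $X$ and $\nabla_y$, \eqref{eq:phi} and \eqref{eq:gradphi} give $\|\nabla_y\psi_0\|+\|\dot\psi_0\|_{H^{-1}_\eps}\lesssim\cN$. Furthermore,
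$$\frac{\cR\phi}{{\sf d}}-h=\frac1{{\sf d}}\int\chi(z'/\ell)\,g\,\dif z'\,.$$
The right-hand side is $O(\ell{\mathcal M}g)$ and its $z$-derivative is $O({\mathcal M}g)$. Since $|e|\lesssim1/\ell$, we get $\|\partial_z\psi_0\|+\|(\psi_0-h)e\|\lesssim\cN$.

Let $\psi$ be given by Lemma \ref{lem:smooth}. The bounds on $\psi$, $\tilde r$ and $\dot{\tilde\phi}$ follow. Finally, $\rho\nabla w+e\ba$ has no singular part, so that
\begin{equation}\label{eq:mreg}
\bmm=\rho\nabla\tilde\phi+\rho\bA+\tilde r\ba+\cA\cdot(\psi,\nabla\psi)\,.
\end{equation}
This gives the bound on $\nabla\tilde\phi$.
\end{proof}

We shall often use the trace inequality
\begin{equation}\label{eq:trace}
\int(1+\kk)\,\psi^2\lesssim\|\psi\|\,\|\psi\|_{H^1}\lesssim\|\phi\|\,\cN\,.
\end{equation}

Next we put the vortical part in the form required by Proposition \ref{prop:wake}. The matrices $D_tM$ and $M\nabla\bu$ have the same singular part, namely $w\partial_Zw\,\bnu\otimes\bnu$. Moreover
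\begin{equation}\label{eq:v}
\bv=\nabla\tilde\phi+\bA+w\nabla\psi+\psi\nabla w\,.
\end{equation}
Choose $\bG\in\cA$ such that $D_t\bG+M\omega\nabla w\in\cA$, which amounts to one integration in $Z$. Set $\bB:=M\bA-\bG\psi$. By \eqref{eq:phiA},
$$D_t\bB=\cA\cdot(\bB,\nabla\tilde\phi)+\cA\cdot(\psi,\nabla\psi,\dot\psi,\bff_2)\,.$$
Substituting \eqref{eq:mreg} and $r=\tilde r+\psi e$ into the mass equation, we find
$$\big\|\ell\,\big(\Delta\tilde\phi+D_t(\tilde r/\rho)+M^{-1}\!:\!\nabla\bB\big)\big\|\lesssim\cN\,.$$
So \eqref{eq:W1}-\eqref{eq:W2} hold with $\bp=\nabla\tilde\phi$, $\varrho=\tilde r/\rho$ and any $S=\cA\cdot(\psi,\nabla\psi)$. Let $\cI$ be as in Proposition \ref{prop:wake}. From that proposition and \eqref{eq:dual}, \eqref{eq:phi}, \eqref{eq:trace}, we infer
\begin{equation}\label{eq:low}
\|\phi(t)\|^2+\|\bA(t)\|^2+\int_0^t\!\!\int\kk|\bA|^2\lesssim\cI(t)^2\,.
\end{equation}

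We call a function of time \emph{negligible} if its integral over $[0,t]$ is $O(\cI(t)(\cI(t)+\cN(t)))$. This is the case for quantities that are $O(\cN^2)$, for time derivatives of quantities that are $O(\|\phi\|\cN)$, and for $\int\psi\,\bg\cdot\bA$ with $\bg\in\cB$.

\begin{lemma}\label{lem:negl}
For all vector fields $\bg\in\cB$, the integrals $\int\psi\,\bg\cdot\bmm$ and $\int\psi\,\bg\cdot\bs$ are negligible.
\end{lemma}

\begin{proof}
Let $G\in\cA$ and $g\in\cB$. Let $\mathsf T$ be either $X$ or a spatial tangential field.

(a) By integration by parts along $\mathsf T$ and \eqref{eq:trace}, the integrals $\int g\psi^2$ and $\int g\psi\,\mathsf T\psi$ are negligible. So is $\int G\psi\,\mathsf Tu$ for any function $u$ with $\|u\|\lesssim\cN$. Since $r=\tilde r+\psi e$, we deduce that $\int G\psi r$ and $\int G\psi\,\mathsf Tr$ are negligible.

(b) The integral $\int g\psi\,\mathsf T\phi$ is negligible. By (a) we may replace $\phi$ by $\tilde\phi$. Write $g=\nabla\cdot\bG_1+G_0$ with $\bG_1,G_0\in\cA$. Then
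$$\int g\psi\,\mathsf T\tilde\phi=\int(G_0\psi-\bG_1\cdot\nabla\psi)\,\mathsf T\tilde\phi-\int\psi\,\bG_1\cdot\mathsf T\nabla\tilde\phi+O(\cN^2)\,.$$
The first term is $O(\cN^2)$ by the duality between $H^1_\eps$ and $H^{-1}_\eps$. The second one is covered by (a).

(c) Let a prime denote multiplication by $I-\bn\otimes\bn$. The components of $\nabla'$ are tangential fields, and $\bg\cdot\ba'$, $\bg\cdot\bal'$, $\eps\bg$ belong to $\cA$. We have
$$\bg'\cdot\bmm=\rho\,\bg\cdot\nabla'\phi+\rho\,\bg'\cdot\bA+r\,\bg\cdot\ba'\,,\qquad\bg'\cdot\bs=\eps\bg\cdot\nabla'r-r\,\bg\cdot\bal'\,.$$
By (a) and (b), the contributions of $\bg'$ are negligible. We may thus assume that $\bg=g\bn$.

(d) Choose $G\in\cA$ with $g\bn-\nabla G\in\cA$. By the mass equation,
$$\int\psi g\,\bn\cdot\bmm=-\int G\psi\,\nabla\cdot\bmm+O(\cN^2)=\int G\psi\,(\dot r+\kappa r)+O(\cN^2)\,,$$
which is negligible by (a). This proves the claim for $\bmm$.

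(e) By Lemma \ref{lem:ode}, there is $H\in\cB$ such that $K(\eps\nabla-\bal)H-g\bn\in\cA$. We multiply the expression of $b$ in \eqref{eq:qfact} by $\psi H$ and integrate. Since $\eps H$ and $QH$ belong to $\cA$, we get
$$\int\psi g\,\bn\cdot\bs=\int\psi Hb-\int\psi H\,\frac{\ba\cdot\bmm}{\rho}-\int QH\psi r+O(\cN^2)\,.$$
The last two integrals have already been treated. The first one is negligible by (b), because $b=\ba\cdot\bA-\dot\phi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
We differentiate the expression of $q$ in \eqref{eq:qfact} along $X$, using \eqref{eq:ham}. The main terms cancel, as $\int b\,\nabla\cdot\bmm+\bmm\cdot\nabla b=0$. The field $X$ preserves $\cA$, and $\bv$, $\eps\nabla r$ are combinations of $\bmm$, $\bs$, $r$. Each remaining term contains a factor $\bmm$, $\bs$, $Qr$ or $\dot Qr$. Hence
$$\frac{\dif q}{\dif t}=-2\int\bmm\cdot(\curl\bA)\,\ba+\int r\,\cA\cdot(\bmm,\bs)+O(\cN^2)\,.$$
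The second integral is negligible by Lemma \ref{lem:negl}, since $r=\tilde r+\psi e$.

For the first one, recall that $\bA=M^{-1}(\bB+\bG\psi)$. We have $M^{-1}=I+\varkappa\,\bn\otimes\bn$ with $\varkappa\in\cA$, and $\nabla\varkappa\wedge\bn$ has no singular part. Therefore
$$\curl\bA=\Omega+\cA\cdot(\bB,\nabla\psi)+\psi\,\cB\,,$$
where $\Omega=\cA\cdot\nabla\bB$ is the skew-symmetric matrix that collects the derivatives of $\bB$. The terms other than $\Omega$ are negligible by Lemma \ref{lem:negl}. By skew-symmetry, $\bmm\cdot\Omega\ba=\rho\,\bv\cdot\Omega\ba$. In \eqref{eq:v} the only singular term is $\psi\nabla w$, and $\nabla w\wedge\ba\in\cA$. Thus
$$\int\bmm\cdot\Omega\ba=\int\nabla\bB\cdot\big(\cA\cdot(\bB,\nabla\tilde\phi)+\cA\cdot(\psi,\nabla\psi)\big)\,,$$
which is negligible by Proposition \ref{prop:wake}. We have proved that $q(t)\lesssim\cI(\cI+\cN)$.

By \eqref{eq:trace}, $\eps\|r\|^2\lesssim\eps\|\tilde r\|^2+\int\eps e^2\psi^2\lesssim\eps\cN^2+\|\phi\|\cN$. With \eqref{eq:qfact} and \eqref{eq:low}, this gives $\cN^2\lesssim\cI(\cI+\cN)+\eps\cN^2$, that is, $\cN\lesssim\cI$. By Gronwall's lemma, $\cN(t)\lesssim\cN(0)+\|\bB(0)\|_{H^1}$. Finally, $\bB(0)=M\bv(0)$ and $\|r\|_{H^1_\eps}+\|\bv\|\lesssim\eps^{-1/2}\cN$.
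\end{proof}

\subsection{Nonlinear estimates}

We now prove Theorem \ref{thm:main}. Fix an even integer $k\geq d/2+3$, and take $s:=2k$, $m:=4k+4$. Let $U=(r,\bv)$ be the difference between the exact and the approximate solutions. We set $D:=\eps\nabla$ and
$$\nn{U}_n:=\|r\|_{H^{n+1}_\eps}+\|\bv\|_{H^n_\eps}\,,\qquad Y:=\nn{U}_{2k}+\eps^N\,,\qquad Y_-:=\nn{U}_{2k-1}+\eps Y\,.$$
We work on a time interval where $Y\leq\eps^{N-2k-4}$. In particular $\eps^{-d/2}Y\leq\eps$. The usual high order estimates for (EK) would have a growth rate $\|\nabla\bu\|_{L^\infty}\simeq1/\eps$. We avoid it by differentiating along $X$ only.

\emph{Step 1. Time derivatives.} Let ${\sf j}U:=(D^{\leq3}r,D^{\leq2}\bv)$. The equation for $U$ has the form $\eps\dot U={\mathcal F}(U)+\eps^{N+1}\cA$, with a compactly supported residual and ${\mathcal F}(0)=0$. The $r$-component of ${\mathcal F}$, its image by $D$, and the $\bv$-component are smooth functions of ${\sf j}U$ and of finitely many elements of $\cA$. The differential $\mathsf A_U$ of ${\mathcal F}$ at $U$ is given by \eqref{eq:ham}, multiplied by $\eps$, with coefficients computed from the exact solution.

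Let $U_l=(r_l,\bv_l):=(\eps X)^lU$. The commutator $[X,D]$ is a combination of the components of $D$. By induction we get, for $l\geq1$,
$$U_{l+1}=\mathsf A_UU_l+\mathsf R_l\,.$$
Up to a residual, the same three components of $\mathsf R_l$ are sums of terms
$$\eps^i\,{\sf F}\prod_{\nu=1}^n{\sf j}U_{l_\nu}\,,\qquad n\geq1\,,\quad i+n\geq2\,,\quad l_\nu\leq l-1\,,\quad\sum l_\nu\leq l\,,$$
where ${\sf F}$ is a smooth function of ${\sf j}U$ and of elements of $\cA$. The terms $U_1-\mathsf A_0U$ and $(\mathsf A_U-\mathsf A_0)U_l$ have a similar form, with $n\geq2$ and indices at most $l$.

We use the product rule $\|fg\|_{H^n_\eps}\lesssim\eps^{-d/2}\|f\|_{H^n_\eps}\|g\|_{H^{n'}_\eps}$, valid for $n'\geq n\geq0$ and $n'>d/2$, together with Moser's composition estimate. If $\nn{U_{l_\nu}}_{2(k-l_\nu)}\lesssim Y$, then ${\sf j}U_{l_\nu}$ is $O(Y)$ in $H_\eps^{2(k-l_\nu)-2}$. In each product, all factors but one have $l_\nu\leq k/2$, and so have a regularity index at least $k-2>d/2$. By induction on $l\leq k$,
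\begin{equation}\label{eq:Ul}
\nn{U_l-\mathsf A_0^lU}_{2(k-l)}\lesssim\eps Y\,,\qquad\nn{U_l}_{2(k-l)}\lesssim Y\,,\qquad\nn{\mathsf R_k}_0\lesssim\eps Y\,.
\end{equation}
In particular, $\nn{U_l}_{2(k-l)-1}\lesssim Y_-$ for $l\leq k-1$, and $\|r_k\|\lesssim Y_-$.

\emph{Step 2. Vorticity.} Let $\eta:=\eps\curl\bv$. Subtracting the two vorticity equations and recalling that $\omega\in\cA$, we get
\begin{equation}\label{eq:eta}
(\partial_t+\bu^\eps\cdot\nabla)\eta+(\nabla\bu^\eps)\eta+\eta(\nabla\bu^\eps)^T=\cA\cdot(\bv,D\bv)+\eps^N\cA\,.
\end{equation}
Apply $D^\gamma$ with $|\gamma|=2k-1$. The linear terms of top order are $O((1+\kk)|D^{2k-1}\eta|+|D^{2k}\bv|)$. The other linear terms are $O(\eps^{-1}Y_-)$ in $L^2$, and the quadratic ones are $O(\eps^{-1-d/2}Y^2)$. With the weight of \eqref{eq:ghost}, this gives
\begin{equation}\label{eq:hi1}
\frac{\dif}{\dif s'}\Big|_{s'=t}\sum_{|\gamma|=2k-1}\int\Theta\,|D^\gamma\eta(s')|^2\lesssim\eps^{-1}YY_-\,.
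\end{equation}
(Recall that $Y\leq\eps^{-1}Y_-$.)

Equation \eqref{eq:eta} is only of first order. It expresses $\eta_{l+1}:=(\eps X)^{l+1}\eta$ as a sum of linear and bilinear terms in $D^{\leq1}\eta_{l'}$ and $D^{\leq1}\bv_{l'}$, whose indices add up to at most $l$. By induction and the product rule, $\eta_l$ is $O(Y_-)$ in $H^{n_l}_\eps$, with $n_l=\min(2k-2-l,2k-2l)$. Taking $l=k$ and commuting $X$ with the curl, we obtain
\begin{equation}\label{eq:etak}
\|\eps\curl\bv_k\|\lesssim Y_-\,.
\end{equation}

\emph{Step 3. Top order energy.} Let $q_U$ be the form \eqref{eq:q} with coefficients computed from the exact solution. By \eqref{eq:Ul}, these coefficients and their images by $X$ are bounded, and so is $\curl\bu^\eps$. We have $\eps\dot U_k=\mathsf A_UU_k+\mathsf R_k$. The same cancellation as in \S~\ref{ss:lin}, with \eqref{eq:Ul} and \eqref{eq:etak}, yields
\begin{equation}\label{eq:hi2}
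\frac{\dif}{\dif t}q_U(U_k)\lesssim Y^2+Y\|\curl\bv_k\|\lesssim\eps^{-1}YY_-\,.
\end{equation}
The principal part of $\mathsf A_0$ is $(r,\bv)\mapsto(-\rho D\cdot\bv,KD\Delta_\eps r)$, with $\Delta_\eps:=\eps^2\Delta$. Since $k$ is even,
$$\nn{\mathsf A_0^kU-(-\rho K)^{k/2}\big(\Delta_\eps^kr,\,D\Delta_\eps^{k-1}D\cdot\bv\big)}_0\lesssim Y_-\,.$$
So $U_k$ controls the top derivatives of $r$ and of $\nabla\cdot\bv$, while $\eta$ controls those of $\curl\bv$. Also $\nn{U_k}_0^2\lesssim q_U(U_k)+C\|r_k\|^2$. If ${\mathcal E}$ is the sum of the two energies in \eqref{eq:hi1} and \eqref{eq:hi2}, we get
$$Y^2\lesssim{\mathcal E}+CY_-^2+\eps^{2N}\,,\qquad|{\mathcal E}|\lesssim Y^2\,.$$
By interpolation, $\eps^{-1}Y_-\lesssim Y+\eps^{-2k}\nn{U}_0$. Gronwall's lemma then gives
\begin{equation}\label{eq:hi}
\sup Y\lesssim Y(0)+\eps^{-2k}\sup\nn{U}_0\,.
\end{equation}

\emph{Step 4. Conclusion.} The pair $U$ solves \eqref{eq:lin} with the source $f=\eps^{-1}(U_1-\mathsf A_0U)$, and $\|f\|_{H^1}\lesssim\eps^{-2-d/2}Y^2+\eps^{N-1}$. Since $Y(0)\lesssim\eps^N$, Proposition \ref{prop:lin} and \eqref{eq:hi} imply
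$$\sup Y\lesssim\eps^{N-2k-3}+\eps^{-2k-4-d/2}\sup Y^2\lesssim\eps^{N-2k-3}\,,$$
where we have used $Y\leq\eps^{N-2k-4}$ and $N\geq8k+8$. For small $\eps$ this improves the assumed bound on $Y$. By continuity and the continuation criterion of \cite{BDD}, the solution exists on $[0,T]$, and $\|U\|_{H^{2k}}\lesssim\eps^{-2k}Y\lesssim\eps^{N-m+1}$. The remaining assertions follow from Proposition \ref{prop:approx}, formula \eqref{eq:repr} and the fact that $\curl\bu^a\in\cA$. \qed

\section*{Appendix}
\addcontentsline{toc}{section}{Appendix}
\setcounter{proposition}{0}
\renewcommand{\theproposition}{A.\arabic{proposition}}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

We return to the notation of \S~\ref{ss:lbvp}. Here `smooth' means smooth up to $\Sigma$ on either side, and data and unknowns have compact support. We extend $\Sigma$, the coefficients and the data to a slightly larger interval $[-t_0,T]$, in such a way that \eqref{eq:collar} still holds and the data vanish near $-t_0$. The extended flow need not solve the Euler equations. We look for solutions vanishing near $-t_0$, so that no compatibility condition arises.

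\begin{proposition}\label{prop:acoustic}
For given smooth $\bA$, the first line of {\rm(LBVP)} has a smooth solution $\phi$. For given smooth $\phi$, the second line has a smooth solution $\bA$.
\end{proposition}

\begin{proof}
The second claim follows from the method of characteristics, since particle paths cross $\Sigma$ transversally, from the $-$ side to the $+$ side.

For the first one, we pull back by the flow of $\bV$, so that $X=\partial_t$. Let ${\mathbb H}:=L^2$ and ${\mathbb V}:=H^1(\R^d\setminus\Gamma_0)$. We say that a bilinear form is \emph{of order one} if it is the sum of a form bounded on ${\mathbb V}\times{\mathbb H}$ and a form bounded on ${\mathbb H}\times{\mathbb V}$. The integral of a product of two traces, taken on either side, is of order one. This is seen by reflecting in $z$ and writing $f_{|z=0}=-\int_0^\infty\partial_z(\beta f)\,\dif z$. The weak formulation reads
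$${\sf m}(\ddot\phi,\zeta)+{\sf s}(\dot\phi,\zeta)+{\sf a}(\phi,\zeta)+{\sf m}_1(\dot\phi,\zeta)+{\sf a}_1(\phi,\zeta)={\sf l}(\zeta)\,,\qquad\forall\zeta\in{\mathbb V}\,,$$
with smooth dependence on $t$. Here ${\sf m}(\phi,\zeta)=\int\phi\zeta/F''$, ${\sf m}_1$ is bounded on ${\mathbb H}$, ${\sf a}_1$ is of order one, and
$${\sf a}(\phi,\zeta)=\int\nabla\phi\cdot\Big(\rho I-\frac{\ba\otimes\ba}{F''}\Big)\nabla\zeta+\phi\zeta\,,\qquad{\sf s}(\phi,\zeta)=\int\frac{\ba}{F''}\cdot(\zeta\nabla\phi-\phi\nabla\zeta)-\int_{\Gamma_t}\lambda(\phi^-\zeta^+-\phi^+\zeta^-)\,.$$
The form ${\sf a}$ is symmetric and coercive by \eqref{eq:collar}, and ${\sf s}$ is skew-symmetric and of order one.

In a Galerkin scheme, take $\zeta=\dot\phi$. The form ${\sf s}$ drops out. In ${\sf l}$ and in the ${\mathbb H}\times{\mathbb V}$ part of ${\sf a}_1$, we integrate by parts in time. Gronwall's lemma then bounds $(\phi,\dot\phi)$ in ${\mathbb V}\times{\mathbb H}$. The derivative $X^k\phi$ solves an equation of the same form. Its source is bounded in ${\mathbb V}'$ by the ${\mathbb V}$ norms of $\phi,\dots,X^{k-1}\phi$, and the time derivative of the source by those of $\phi,\dots,X^k\phi$. By induction we get a solution in $C^\infty([-t_0,T];{\mathbb V})$. Elliptic regularity for the Neumann problem associated with ${\sf a}$ improves $C^\infty_tH^n$ to $C^\infty_tH^{n+1}$, for every $n\geq1$. Finally, the support is compact, because for large $|x|$ the equation is the wave equation with constant coefficients.
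\end{proof}

\begin{proposition}\label{prop:lbvp}
For all smooth data, {\rm(LBVP)} has a smooth solution.
\end{proposition}

\begin{proof}
Let $\bA^0$ solve the second line with $\phi=0$, and let $\phi^0$ solve the first line with $\bA=\bA^0$. Then, with zero data, let $\bA^{n+1}$ solve the second line with $\phi=\phi^n$, and $\phi^{n+1}$ the first line with $\bA=\bA^{n+1}$. It suffices to prove that $2^n(\phi^n,\bA^n)$ is bounded in every Sobolev space, for then $\sum(\phi^n,\bA^n)$ is a solution.

The vector $(\phi,\bA):=(2^n\phi^n,2^n\bA^n)_{n\leq n_0}$ is smooth. It solves (LBVP), except that in the second line $\phi$ is multiplied by a constant matrix of norm at most $2$. We prove an a priori estimate for such systems, independent of $n_0$. Fix $k\geq1$, and let $\tn{f}_k$ be the sum of the $L^2$ norms, at time $t$, of the space-time derivatives of order at most $k$, taken off $\Sigma$. Set
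$$\cN:=1+\tn{\phi}_{k+1}+\tn{\bA}_k\,,\qquad\cI(t)^2:=1+\int_{-t_0}^t\cN^2\,.$$
Constants may depend on $k$ and on the data. By integration in time, $\tn{\phi}_k+\tn{\bA}_{k-1}\lesssim\cI$.

\emph{Step 1. The vortical part.} Let $\cZ$ consist of $X$ and of finitely many smooth spatial fields generating those tangent to $\Gamma_t$. Let $\bB^\flat$, $\bp$ and $\varrho$ collect, for $|\gamma|\leq k$, the functions
$$\cZ^\gamma(M\bA)\,,\qquad\nabla\cZ^\gamma\phi\,,\qquad-D_t\cZ^\gamma\phi/(\rho F'')\,.$$
On each side of $\Sigma$, $[D_t,\cZ]$ is a combination of $D_t$ and $\cZ$. So $D_t\bB^\flat=c_1\bB^\flat+c_2\bp$ up to data, and $\nabla\cdot\bp+D_t\varrho+c_0\nabla\bB^\flat$ is $O(\cN)$ in $L^2$, with piecewise smooth $c_i$. The jump $[\bB^\flat]$ is a combination of traces of the $\cZ^\gamma\phi$ and of data. By reflection, it is the trace of a Lipschitz function $\psi_0$, supported in $|z|\leq2z_0$, with $\|\psi_0\|_{H^1}+\|\dot\psi_0\|\lesssim\cN$ and $\|\psi_0\|\lesssim\cI$.

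We now introduce an auxiliary $\eps$, and let $\psi$ be given by Lemma \ref{lem:smooth}. For a piecewise smooth $f$, let $f^\eps:=\vartheta(z/\eps)f^++(1-\vartheta(z/\eps))f^-$ in the collar and $f^\eps:=f$ elsewhere, where $f^\pm$ are smooth extensions from the two sides. We glue in this way $\bu$, $c_i$, $\bp$ and $\varrho$, and we set
$$\bB:=(\bB^\flat)^\eps-\vartheta(z/\eps)\,\psi\,.$$
In the layer $0\leq z\leq\eps$, we have $\bB^{\flat,+}-\bB^{\flat,-}-\psi=O(\eps)$. So $\nabla\bB$ and all the integrands in \eqref{eq:W1}-\eqref{eq:W2} remain bounded there as $\eps\to0$. These two estimates thus hold with $\cN+O(\eps^{1/2})$ in place of $\cN$, where only the $O(\eps^{1/2})$ depends on the solution. We apply Proposition \ref{prop:wake} and let $\eps\to0$. With $(\phi_k,\bA_k):=X^k(\phi,\bA)$, we obtain
\begin{equation}\label{eq:A1}
\tn{\bA}_k+\|\bA_k^\pm\|_{L^2(\Sigma_t)}\lesssim\cI\,,\qquad\Big|\int_{-t_0}^t\!\int\rho\,(\nabla\phi_k+\bA_k)\cdot(\curl\bA_k)\,\ba\Big|\lesssim\cI(\cI+\cN)\,,
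\end{equation}
where $\Sigma_t$ is the part of $\Sigma$ before time $t$. In the first estimate, the normal derivatives of $\bA$ are recovered from the $\cZ^\gamma\bA$ and from $\tn{\phi}_k$ by means of the transport equation.

\emph{Step 2. Time derivatives of the potential.} Let $r_k,\bv_k,\bmm_k,b_k$ be associated with $(\phi_k,\bA_k)$ by \eqref{eq:weber}. Both $\dot r_k+\nabla\cdot\bmm_k$ and $\dot\bv_k+\nabla b_k+(\curl\bA_k)\ba$ are $O(\cN)$ in $L^2$. On $\Sigma$ we have $\bmm_k^\pm\cdot\bnu-\lambda b_k^\mp=G^\pm$, where $G^\pm$ involves at most $k$ derivatives of $\phi$ and $k-1$ derivatives of $\bA$. Thus $G^\pm$ are the traces of a function $G$, supported in the collar, with $\tn{G}_1\lesssim\cN$ and $\|G\|\lesssim\cI$. The positive definite energy $q_k:=\int\rho|\bv_k|^2+2r_k\ba\cdot\bv_k+F''r_k^2$ satisfies
$$\frac12\frac{\dif q_k}{\dif t}=-\int\rho\,\bv_k\cdot(\curl\bA_k)\,\ba+\int_{\Gamma_t}[b_k\,\bmm_k\cdot\bnu]+O(\cN^2)\,.$$
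The terms in $\lambda$ cancel in the jump, which reduces to $[(\ba\cdot\bA_k-\dot\phi_k)\,G]$. The part involving $\bA_k$ is controlled by \eqref{eq:A1}. For the other part we integrate, on each side, the identity
$$\partial_z(G\dot\phi_k)=X(G\,\partial_z\phi_k)+\partial_zG\,\dot\phi_k-\dot G\,\partial_z\phi_k\,.$$
With \eqref{eq:A1}, this gives $\|\dot\phi_k\|^2+\|\phi_k\|_{H^1}^2\lesssim\cI(\cI+\cN)$.

\emph{Step 3. Space derivatives.} For $l\leq k-1$, the elliptic estimate for the Neumann problem gives
$$\|X^l\phi\|_{H^{k+1-l}}\lesssim\|X^{l+1}\phi\|_{H^{k-l}}+\|X^{l+2}\phi\|_{H^{k-l-1}}+\tn{\phi}_k+\tn{\bA}_k+1\,.$$
By descending induction on $l$ we get $\cN^2\lesssim\cI(\cI+\cN)$. Gronwall's lemma shows that $\cN$ is bounded independently of $n_0$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{A89} S.~Alinhac. Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels. \emph{Comm. Partial Differential Equations}, 14:173--230, 1989.

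\bibitem{A01} S.~Alinhac. The null condition for quasilinear wave equations in two space dimensions I. \emph{Invent. Math.}, 145:597--618, 2001.

\bibitem{AV} C.~Audiard and M.-A.~Vassenet. On the zero capillarity limit for the Euler--Korteweg system. arXiv:2502.10034, 2025.

\bibitem{B98} S.~Benzoni-Gavage. Stability of multi-dimensional phase transitions in a van der Waals fluid. \emph{Nonlinear Anal.}, 31:243--263, 1998.

\bibitem{BC} S.~Benzoni-Gavage and J.-F.~Coulombel. Amplitude equations for weakly nonlinear surface waves in variational problems. arXiv:1510.01119, 2015.

\bibitem{BDD} S.~Benzoni-Gavage, R.~Danchin, and S.~Descombes. On the well-posedness for the Euler--Korteweg model in several space dimensions. \emph{Indiana Univ. Math. J.}, 56:1499--1579, 2007.

\bibitem{BDDJ} S.~Benzoni-Gavage, R.~Danchin, S.~Descombes, and D.~Jamet. Structure of Korteweg models and stability of diffuse interfaces. \emph{Interfaces Free Bound.}, 7:371--414, 2005.

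\bibitem{BR} S.~Benzoni-Gavage and M.~D.~Rosini. Weakly nonlinear surface waves and subsonic phase boundaries. \emph{Comput. Math. Appl.}, 57:1463--1484, 2009.

\bibitem{Chen} X.~Chen. Spectrum for the Allen--Cahn, Cahn--Hilliard, and phase-field equations for generic interfaces. \emph{Comm. Partial Differential Equations}, 19:1371--1395, 1994.

\bibitem{CS} J.-F.~Coulombel and P.~Secchi. Nonlinear compressible vortex sheets in two space dimensions. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 41:85--139, 2008.

\bibitem{dMS} P.~de~Mottoni and M.~Schatzman. Geometrical evolution of developed interfaces. \emph{Trans. Amer. Math. Soc.}, 347:1533--1589, 1995.

\bibitem{DGKR} W.~Dreyer, J.~Giesselmann, C.~Kraus, and C.~Rohde. Asymptotic analysis for Korteweg models. \emph{Interfaces Free Bound.}, 14:105--143, 2012.

\bibitem{GT} J.~Giesselmann and A.~E.~Tzavaras. Stability properties of the Euler--Korteweg system with nonmonotone pressures. \emph{Appl. Anal.}, 96:1528--1546, 2017.

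\bibitem{GX} J.~Goodman and Z.~Xin. Viscous limits for piecewise smooth solutions to systems of conservation laws. \emph{Arch. Ration. Mech. Anal.}, 121:235--265, 1992.

\bibitem{GMWZ} O.~Gu\`es, G.~M\'etivier, M.~Williams, and K.~Zumbrun. Existence and stability of multidimensional shock fronts in the vanishing viscosity limit. \emph{Arch. Ration. Mech. Anal.}, 175:151--244, 2005.

\bibitem{Koch} H.~Koch. Mixed problems for fully nonlinear hyperbolic equations. \emph{Math. Z.}, 214:9--42, 1993.

\bibitem{LP} J.-L.~Lions and J.~Peetre. Sur une classe d'espaces d'interpolation. \emph{Publ. Math. IH\'ES}, 19:5--68, 1964.

\bibitem{LS} J.~Luk and J.~Speck. The hidden null structure of the compressible Euler equations and a prelude to applications. \emph{J. Hyperbolic Differ. Equ.}, 17:1--60, 2020.

\bibitem{Majda} A.~Majda. The stability of multidimensional shock fronts. \emph{Mem. Amer. Math. Soc.}, 41(275), 1983.

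\bibitem{Slemrod} M.~Slemrod. Admissibility criteria for propagating phase boundaries in a van der Waals fluid. \emph{Arch. Ration. Mech. Anal.}, 81:301--315, 1983.

\end{thebibliography}
\end{document}
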